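\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\FV}{\operatorname{FV}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Mass}{\mathbf{M}}
\newcommand{\tN}{\widetilde N}
\newcommand{\tK}{\widetilde K}
\newcommand{\tL}{\widetilde L}
\newcommand{\fg}{\mathfrak g}
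\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}

\begin{document}

\title{Unavoidable Singularities and the Regularity of Harmonic Map Flow into Aspherical Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how far the Eells-Sampson theorem extends among closed aspherical targets. First, we show that there are closed aspherical manifolds on which it fails for \emph{every} Riemannian metric: each metric admits infinitely many minimal two-spheres, as well as a harmonic map flow from $S^2$ that blows up in finite time. Second, we prove that the flow is always globally smooth if the universal cover of the target carries expanding vector fields. This includes all two-step nilmanifolds and all aspherical geometric three-manifolds. Third, we construct three-step nilmanifolds, as close to flat as one wishes, that contain harmonic spheres of any prescribed dimension and into which the flow blows up. The last two results answer a question of Cheeger-Haslhofer-Naber.
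\end{abstract}

\section{Introduction and main results}

This paper is concerned with the question of which target manifolds allow the harmonic map flow to become singular. We exhibit an obstruction to regularity that is invisible to the higher homotopy groups, and we give a criterion for regularity that does not involve the sign of the curvature.

Let $M^m$ and $N$ be closed Riemannian manifolds. The harmonic map flow
\begin{equation}\label{e:hmf}
\partial_t u=\tau(u),\qquad u|_{t=0}=u_0\in C^\infty(M,N),
\end{equation}
is the downward gradient flow of $E(u)=\frac12\int_M\abs{\D u}^2$. We say that $N$ has the \emph{Eells-Sampson property} if (\ref{e:hmf}) has a smooth solution for all $t\geq0$, whatever $M$ and $u_0$ are. By \cite{ES}, targets of nonpositive sectional curvature have this property.

For other targets there are the weak solutions of Chen-Struwe \cite{CS}. Their regularity is governed by the harmonic $k$-spheres in $N$, i.e.\ the nonconstant smooth harmonic maps $S^k\to N$, and by the selfsimilarly shrinking solutions, which are called quasi-harmonic spheres. If $N$ has no harmonic two-spheres, then Lin \cite{Lin} and Lin-Wang \cite{LW} obtained strong compactness and improved bounds for the singular set. Cheeger-Haslhofer-Naber \cite{CHN} made these bounds quantitative; see \cite{FWWZ} for later refinements.

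The known topological obstructions all come from the higher homotopy groups. If $N$ is not aspherical, i.e.\ if its universal cover $\tN$ is not contractible, then every metric admits a harmonic two-sphere by Sacks-Uhlenbeck \cite{SU}. If $\pi_m(N)\neq0$ for some $m\geq3$, then every metric admits a flow from $S^m$ that blows up, by Chen-Ding \cite{CD}. The regularity theory above therefore concerns aspherical targets, and one would like to know which of them it covers. In \cite[Sec.~4]{CHN}, harmonic two-spheres are ruled out in three-dimensional nilmanifolds and solvmanifolds by an argument of Rosenberg. It is asked there whether a nilmanifold with a left invariant metric can contain a harmonic two-sphere, and what happens for harmonic $k$-spheres.

\subsection{Singularities for every metric}

Our first main result shows that asphericity is not enough, however the metric is chosen. Recall that a harmonic two-sphere is a branched minimal immersion. It is called \emph{prime} if it is not a multiple branched cover of another one.

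\begin{theorem}\label{t:obstruction}
There is a closed aspherical smooth manifold $N$ such that the following holds for every Riemannian metric on $N$.
\begin{enumerate}
\item[(a)] There are prime harmonic two-spheres in $N$ of arbitrarily large area.
\item[(b)] There is a nonempty $C^1$-open set of smooth maps $u_0:S^2\to N$ for which the flow (\ref{e:hmf}) blows up in finite time.
\end{enumerate}
\end{theorem}

Thus no metric on $N$ has the Eells-Sampson property, and none satisfies the hypothesis of the improved regularity theorems in \cite{Lin,LW,CHN}. Using the domains $S^2\times T^{m-2}$, one gets blowup in every dimension $m\geq2$.

\begin{remark}
The obstruction lies in the fundamental group. Every two-sphere in $\tN$ can be filled, but for some spheres the volume required is doubly exponential in the area. Groups with this property were constructed by Barnard-Brady-Dani \cite{BBD}. The idea that hard filling problems trap a variational process is due to Gromov \cite[5.C]{Gromov} and Nabutovsky \cite{Nab}, who applied it to contractible closed geodesics. For two-spheres there is the additional difficulty that an area bound does not control the diameter. The idea of forcing blowup in finite time by keeping two bubbles far apart goes back to Qing-Tian \cite{QT} and was carried out by Chen-Li \cite{CL}, for targets with nontrivial $\pi_2$.
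\end{remark}

\subsection{Regularity for targets with expanding vector fields}

In the positive direction, we replace the curvature assumption by the following condition.

\begin{definition}\label{d:expansive}
A Riemannian manifold $(\tN,g)$ is \emph{expansive} if for every compact set $Z\subset\tN$ there is a smooth vector field $X$ such that $\cL_Xg$ is positive definite on $Z$.
\end{definition}

\begin{remark}
By the Hahn-Banach theorem, applied to the functions $w\mapsto\cL_Xg(w,w)$ on the unit tangent bundle over $Z$, this says exactly that $\tN$ contains no nonzero stationary $1$-varifold with compact support. We will not use this reformulation.
\end{remark}

\begin{theorem}\label{t:regularity}
If the universal cover of $N$ is expansive, then $N$ has the Eells-Sampson property and admits no harmonic $k$-spheres for any $k\geq2$. Moreover, for every $t_0>0$ the solution of (\ref{e:hmf}) satisfies
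\begin{equation}\label{e:gradient}
\abs{\D u}\leq C\qquad\text{on } M\times[t_0,\infty),
\end{equation}
where $C$ depends only on $M$, $N$, $t_0$ and an upper bound for $E(u_0)$.
\end{theorem}

As usual, it follows from (\ref{e:gradient}) that $u(t)$ subconverges smoothly to a harmonic map homotopic to $u_0$.

\begin{remark}
The gradient of a strictly convex function is an expanding field. That case has a long history, which includes the work of Gordon \cite{Gordon}, the global existence theorem of Ding-Lin \cite{DL}, and the Liouville theorems for quasi-harmonic spheres in \cite{LY,LS}. In Theorem \ref{t:regularity}, $X$ need not be a gradient, and its growth is unrestricted. The proof is a dimension reduction based on \cite{LW}.
\end{remark}

The freedom to use fields that are not gradients gives many examples with curvature of both signs.

\begin{corollary}\label{c:examples}
The conclusions of Theorem \ref{t:regularity} hold if $\tN$ is isometric to one of the following:
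\begin{enumerate}
\item[(i)] a nilpotent Lie group of step at most two, with any left invariant metric;
\item[(ii)] a nilpotent Lie group with a left invariant Ricci soliton metric;
\item[(iii)] a semidirect product $\R^n\rtimes\R$, with any left invariant metric.
\end{enumerate}
In particular, they hold for all closed three-manifolds modelled on one of the six aspherical Thurston geometries, including $\mathrm{Nil}$, $\mathrm{Sol}$ and $\widetilde{\mathrm{SL}}_2(\R)$.
\end{corollary}

For the three-dimensional examples of \cite{CHN}, this improves partial regularity to full regularity.

\subsection{Harmonic spheres in nilmanifolds}

Our third result shows that the restriction on the step in Corollary \ref{c:examples}(i) is optimal. Together, the two statements answer the question from \cite{CHN}.

\begin{theorem}\label{t:nil}
For every $k\geq1$ there is a simply connected three-step nilpotent Lie group $G$, with a left invariant metric and with isomorphic lattices $\Gamma_j$ satisfying $\diam(\Gamma_j\backslash G)\to0$, such that:
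\begin{enumerate}
\item[(a)] $G$ contains a minimally embedded round $k$-sphere. In particular, each $\Gamma_j\backslash G$ admits a harmonic $k$-sphere.
\item[(b)] If $k\geq2$, then for each $j$ there is a smooth map $u_0:S^{k+1}\to\Gamma_j\backslash G$ for which the flow (\ref{e:hmf}) blows up in finite time.
\end{enumerate}
\end{theorem}

\begin{remark}
After rescaling, these targets have diameter $1$ and $\abs{\sec}\leq\eps$, with $\eps$ as small as we like. So the Eells-Sampson theorem does not extend to almost flat manifolds. For $k=1$, part (a) gives a closed geodesic in a homogeneous space diffeomorphic to Euclidean space.
\end{remark}

\begin{remark}
These results are not a classification. We do not claim that expansiveness is necessary for the Eells-Sampson property, and we leave open whether every closed aspherical three-manifold carries a metric with this property.
\end{remark}

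\textbf{Organization of the paper.} Theorem \ref{t:obstruction} is proved in Section \ref{s:obstruction}. Section \ref{s:regularity} contains the proofs of Theorem \ref{t:regularity} and Corollary \ref{c:examples}. The nilmanifolds of Theorem \ref{t:nil} are constructed in Section \ref{s:nil}. The three sections are independent of each other.

\section{Singularities forced by the fundamental group}\label{s:obstruction}

In this section we prove Theorem \ref{t:obstruction}. We first describe $N$, together with a function $\phi$ that measures how hard a sphere is to fill. We then show, by cutting and counting, that spheres of almost optimal area omit some value of $\phi$. Since the flow decreases energy, it cannot carry a sphere across this value.

\subsection{The manifold}

By a \emph{sphere} we mean a Lipschitz map $f$ defined on $S^2$. We write $[f]=f_*[S^2]$ for the associated integral current, and $\Area f$ for the area counted with multiplicity. A finite collection of spheres can be joined by paths to form a single sphere, without changing the total current or the total area.

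Simplicial complexes carry their standard piecewise Euclidean metrics. If $K$ is a finite aspherical complex and $z$ is a compactly supported integral $2$-cycle in $\tK$, then $\FV(z)$ denotes the infimum of the masses $\Mass(S)$ of compactly supported integral currents with $\partial S=z$. We use the following two theorems.

\begin{theorem}[Barnard-Brady-Dani \cite{BBD}]\label{t:BBD}
There are a finite aspherical simplicial complex $K$ and $c>0$ such that for every large $x$ there is a sphere $f$ in $\tK$ with $\Area f\leq x$ and $\FV([f])\geq\exp(\exp(cx))$.
\end{theorem}

The result in \cite{BBD} is phrased in terms of the two-dimensional Dehn function, which uses fillings by balls. This makes no difference, since for two-spheres a filling by a chain can be converted into a filling by a ball of comparable volume; see \cite{White,ABDY}.

\begin{theorem}[Davis {\cite{Davis83}, \cite[Sec.~11.1]{Davis}}]\label{t:Davis}
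For every finite aspherical complex $L$ there are a closed aspherical smooth manifold $N$ and maps $i:L\to N$ and $r:N\to L$ such that $r\circ i$ is homotopic to the identity.
\end{theorem}

Let $N$ be the manifold obtained from $L=K\vee S^1$, and fix an arbitrary Riemannian metric on it. We triangulate $N$ smoothly by simplices of diameter less than $1$, so finely that $r$ can be taken simplicial. We take $i$ and the homotopy to be Lipschitz. Constants $c,C$ in this section may depend on all of these choices. Choose lifts $\tilde\imath,\tilde r$ to the universal covers such that the homotopy lifts to one from $\tilde r\circ\tilde\imath$ to the identity.

The space $\tL$ is a tree-like union of copies of $\tK$ and of lines. Fix one copy of $\tK$, a lift $o\in\tK$ of the wedge point, and the line $\ell$ through $o$. Identify $\ell$ with $\R$ so that $o$ corresponds to $0$ and the lifts of the wedge point correspond to the integers. There are retractions
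$$
\pi_K:\tL\to\tK,\qquad \pi_\ell:\tL\to\ell=\R,
$$
which collapse each component of the complement of $\tK$, respectively of $\ell$, to the point where it is attached. Note that $\pi_K\equiv o$ on $\{\pi_\ell\neq0\}$. We set
$$
p=\pi_K\circ\tilde r,\qquad H=\pi_\ell\circ\tilde r,\qquad \phi(z)=\FV(p_*z)
$$
for compactly supported integral $2$-cycles $z$ in $\tN$, and we abbreviate $\phi([f])$ to $\phi(f)$. The maps $p$ and $H$ are Lipschitz, and $p$ is simplicial. Hence
\begin{equation}\label{e:phi1}
\phi(-z)=\phi(z),\qquad\phi(z+z')\leq\phi(z)+\phi(z'),\qquad \phi(\partial S)\leq C\,\Mass(S).
\end{equation}
In particular, $\phi$ is continuous along smooth families of spheres. Let $\gamma$ be the deck transformation of $\tN$ that corresponds under $i$ to the unit translation along $\ell$. Then
\begin{equation}\label{e:phi2}
H\circ\gamma=H+1,\qquad\text{and}\qquad \phi(z+z')=\phi(z)\quad\text{if }\spt z'\subset\{H\neq0\}.
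\end{equation}

\begin{definition}
For $v>0$, let $a(v)$ be the infimum of $\Area f$ over all spheres $f$ in $\tN$ with $\phi(f)\geq v$.
\end{definition}

The function $a$ is nondecreasing. If $f$ is as in Theorem \ref{t:BBD}, then $\tilde\imath\circ f$ has area at most $Cx$. By the lifted homotopy, the cycle $p_*[\tilde\imath\circ f]-[f]$ bounds a current of mass at most $Cx$. Therefore
\begin{equation}\label{e:loglog}
a(v)\leq C\log\log v\qquad\text{for large }v.
\end{equation}

\subsection{Cutting and counting}

For a sphere $f$ in $\tN$, let $\mu_f$ be the pushforward under $f$ of its area measure.

\begin{lemma}[Deformation]\label{l:deformation}
There is $c_1>0$ with the following property. For every sphere $f$ in $\tN$ there is a simplicial integral $2$-cycle $P$ with
$$
\Mass(P)\leq C\Area f,\qquad \abs{\phi(f)-\phi(P)}\leq C\Area f,
$$
such that every point $x\in\spt P$ is \emph{heavy}, meaning that $\mu_f(B_2(x))\geq c_1$. Moreover, $\phi$ is bounded on spheres of bounded area.
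\end{lemma}

\begin{proof}
The deformation theorem of Federer-Fleming (see \cite[Thm.~10.3.3]{Epstein} for triangulated manifolds) gives $[f]=P+\partial S$ with $\Mass(P)+\Mass(S)\leq C\Area f$. The cycle $P$ is obtained by radial projections within the simplices, each of which increases the mass in that simplex by at most a fixed factor. So the coefficient of a $2$-simplex in $P$ is bounded by $C$ times the $\mu_f$-measure of its star. Since the coefficients are integers, the points of $\spt P$ are heavy for a suitable $c_1$.

If $\Area f$ is bounded, then $p_*P$ is a sum of boundedly many simplicial cycles of bounded mass with connected support. Up to deck transformations of $\tK$ there are only finitely many of these, and each has finite filling volume. This proves the last claim.
\end{proof}

In particular, $a(v)\to\infty$ as $v\to\infty$. Let $\eps_0>0$ be a lower bound for the energy of harmonic two-spheres in $N$ (see \cite{SU}), and put
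$$
\delta=\tfrac1{10}\min\{c_1,\eps_0\}.
$$

\begin{lemma}[Cutting]\label{l:cutting}
Let $f$ be a smooth sphere in $\tN$ with $\Area f\leq A$. Let $\rho:\tN\to\R$ be smooth with $\abs{\D\rho}\leq\kappa$, and let $I$ be an interval of length at least $C\kappa A$. Then there are $s\in I$ and spheres $f^\pm$ such that
$$
[f]=[f^-]+[f^+],\qquad \Area f^\pm\leq\mu_f(\{\pm(\rho-s)>0\})+\delta/2,
$$
and $\spt[f^\pm]$ lies within distance $1$ of $\{\pm(\rho-s)\geq0\}$.
\end{lemma}

\begin{proof}
By Sard's theorem and the coarea inequality, there is a regular value $s\in I$ of $\rho\circ f$ for which the image of the level set has length $l\leq2\kappa A/\abs I$, counted with multiplicity. If the constant in the statement is large, then $l$ is small. The level set consists of finitely many circles. We cone off the image of each of them by a disc of diameter less than $1$. These discs have total area at most a constant times $l^2$, which we may assume is less than $\delta/2$. Cutting $S^2$ along the circles and gluing in the discs produces finitely many spheres, in which each disc appears twice with opposite orientations. Let $f^\pm$ be obtained by joining those that come from $\{\pm(\rho\circ f-s)>0\}$.
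\end{proof}

The next proposition is the key step.

\begin{proposition}[Barrier]\label{p:barrier}
There are arbitrarily large $v$ with the following properties, where $a=a(v)$.
\begin{enumerate}
\item Every sphere $f$ with $\phi(f)\geq v/4$ satisfies $\Area f\geq a-\delta$.
\item There is $v_*\in(v/2,v)$ such that no sphere with $\Area f\leq a+4\delta$ satisfies $\phi(f)=v_*$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $a(v)-a(v/4)>\delta$ for all large $v$, then $a(v)\geq c\log v$, contrary to (\ref{e:loglog}). So there are arbitrarily large $v$ satisfying the first property. Fix such a $v$, with $a\geq1$.

Let $f$ be a smooth sphere with $\Area f<a+5\delta$ and $\phi(f)\geq v/2$. We claim that its set of heavy points has diameter at most $Ca$. Otherwise, take heavy points $x,y$ whose distance $d$ is a large multiple of $a$. Choose a smooth $\rho$ with $\abs{\rho-d(x,\cdot)}\leq1$ and $\abs{\D\rho}\leq2$, and apply Lemma \ref{l:cutting} with $I=(3,d-3)$. The balls $B_2(x)$ and $B_2(y)$ lie on opposite sides of the cut, so
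$$
\Area f^\pm\leq a+5\delta-c_1+\delta/2<a-\delta.
$$
By (\ref{e:phi1}), one of the two pieces has $\phi\geq v/4$. This contradicts the first property and proves the claim.

Let $P$ be given by Lemma \ref{l:deformation}. By the claim, $p_*P$ is a simplicial cycle in $\tK$ of mass at most $Ca$, whose support has diameter at most $Ca$. After a deck transformation, which does not change $\FV$, it lies in a fixed ball of radius $Ca$. This ball contains at most $e^{Ca}$ two-simplices. Hence there are at most $(2e^{Ca}+1)^{Ca}$ possible values of $\phi(P)$. It follows that $\phi(f)$ lies in a set $J$, independent of $f$, which is a finite union of closed intervals of total length at most $\exp(Ca^2)$.

By (\ref{e:loglog}) we have $\exp(Ca^2)<v/2$ if $v$ is large, so we can pick $v_*\in(v/2,v)\setminus J$. Finally, mollification approximates any sphere by smooth ones, with convergence of both the area and $\phi$. Since $J$ is closed, the second property follows.
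\end{proof}

\subsection{Conclusion of the argument}

Since $S^2$ is simply connected, we may regard flows from $S^2$ as taking values in $\tN$. Recall that $\Area f\leq E(f)$, with equality for harmonic two-spheres. Conversely, a smooth sphere $f$ can be reparametrized so that its energy is arbitrarily close to its area. To see this, apply the uniformization theorem to $f^*g+\eps g_{S^2}$.

We also need the following consequence of the no-neck theorem.

\begin{lemma}\label{l:noneck}
For every $A$ there are $\eps>0$ and $d<\infty$ such that every smooth $f:S^2\to\tN$ with $E(f)\leq A$ and $\|\tau(f)\|_{L^2}\leq\eps$ satisfies $\diam f(S^2)\leq d$.
\end{lemma}

\begin{proof}
Consider a sequence $f_k$ with $E(f_k)\leq A$ and $\|\tau(f_k)\|_{L^2}\to0$. By Qing-Tian \cite{QT}, a subsequence of the projections to $N$ converges to a bubble tree without necks. Thus $S^2$ is covered by boundedly many connected sets, on each of which the projected maps either have small oscillation, or converge uniformly after rescaling to a compact piece of a harmonic map. In both cases the lifts $f_k$ have bounded oscillation on that set. So $\diam f_k(S^2)$ is bounded along the subsequence, and the lemma follows by contradiction.
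\end{proof}

\begin{proof}[Proof of Theorem \ref{t:obstruction}(b)]
Fix $v$, $a$ and $v_*$ as in Proposition \ref{p:barrier}, and choose a sphere $f$ with $\phi(f)\geq v$ and $\Area f<a+\delta$. Let $j$ be a large integer and put $\phi_j(z)=\phi(\gamma^{-j}_*z)$. By (\ref{e:phi2}), the sphere obtained by joining $f$ and $\gamma^j\circ f$ has $\phi\geq v$ and $\phi_j\geq v$. After smoothing and reparametrizing it, we obtain a smooth map $u_0$ with
\begin{equation}\label{e:data}
E(u_0)<2a+2\delta,\qquad \phi(u_0)>v_*,\qquad \phi_j(u_0)>v_*.
\end{equation}
These conditions are open in $C^1$. Let $u$ be the flow starting from any map that satisfies them.

We claim that $\phi(u(t))>v_*$ and $\phi_j(u(t))>v_*$ for as long as $u$ is smooth. If not, consider the first time $t$ at which one of the two equals $v_*$. Choose a smooth function $\rho$ with $\abs{\rho-H}\leq1$ and $\abs{\D\rho}\leq C$. For $j$ large, Lemma \ref{l:cutting} applies to $u(t)$ with $I=(j/3,2j/3)$. It gives spheres $f^\pm$ with
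$$
\Area f^-+\Area f^+\leq2a+3\delta,\qquad \spt[f^-]\subset\{H<j\},\qquad \spt[f^+]\subset\{H>0\}.
$$
By (\ref{e:phi2}),
$$
\phi(f^-)=\phi(u(t)),\qquad \phi(\gamma^{-j}\circ f^+)=\phi_j(u(t)).
$$
Both numbers are at least $v_*$. By the first part of Proposition \ref{p:barrier}, each of the two spheres has area at least $a-\delta$, and so each has area at most $a+4\delta$. Since one of the two numbers equals $v_*$, this contradicts the second part. The claim is proved.

By the claim and (\ref{e:phi2}), the image of $u(t)$ always meets both $\{H=0\}$ and $\{H=j\}$. Its diameter is therefore at least $cj$. If $u$ were smooth for all time, then $\int_0^\infty\|\tau(u)\|_{L^2}^2\,dt\leq E(u_0)$, and Lemma \ref{l:noneck} would give a time at which the diameter is at most $d$. Here $d$ depends on $a$ but not on $j$. So for $j>d/c$ the flow blows up in finite time.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:obstruction}(a)]
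Let $v$, $a$ and $v_*$ be as in Proposition \ref{p:barrier}. Choose a smooth $u_0$ with $E(u_0)<a+\delta$ and $\phi(u_0)>v_*$, and let $u$ be its flow on the maximal interval $[0,T)$. By the proposition, $\phi(u(t))>v_*>v/2$ for all $t<T$. We claim that there is a harmonic two-sphere $\omega$ in $\tN$ with
\begin{equation}\label{e:hardsphere}
\Area\omega\leq a+\delta,\qquad \phi(\omega)\geq v/4-1.
\end{equation}

If $\abs{\D u}$ is bounded, then $T=\infty$, and along a sequence $t_k\to\infty$ the projections of $u(t_k)$ converge smoothly to a harmonic map. For large $k$, the lift of this map that is close to $u(t_k)$ satisfies (\ref{e:hardsphere}).

Otherwise, choose $(x_k,t_k)$ with $t_k\to T$ at which $\abs{\D u}$ attains its maximum over $S^2\times[0,t_k]$, and rescale parabolically so that this maximum becomes $1$. The integral $\iint\abs{\partial_tu}^2$ is finite and scale invariant. Hence a subsequence of the rescaled maps at time $t_k$, projected to $N$, converges smoothly on compact sets to a nonconstant harmonic map $\R^2\to N$ of energy at most $a+\delta$. By \cite{SU}, the limit extends to a harmonic two-sphere.

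Fix a large circle in $\R^2$, and then take $k$ large. The image of the corresponding circle under $u(t_k)$ is as short as we like. Cutting along it and gluing in a small disc gives $[u(t_k)]=[f']+[f'']$, where $f'$ comes from the inside of the circle. For a suitable lift $\omega$ of the limit, $[f']-[\omega]$ bounds a current of small mass, so $\phi(f')\leq\phi(\omega)+1$. The inside carries area at least $\eps_0-\delta$, so
$$
\Area f''\leq a+3\delta-\eps_0<a-\delta.
$$
Proposition \ref{p:barrier} now gives $\phi(f'')<v/4$. Thus $\phi(f')>v/4$, which proves (\ref{e:hardsphere}).

By \cite{GOR}, the projection of $\omega$ is a branched cover of a prime harmonic two-sphere. Let $\omega'$ be the corresponding lift of the latter. The degree of the cover is at most $(a+\delta)/\eps_0$, so by (\ref{e:phi1}), (\ref{e:loglog}) and (\ref{e:hardsphere}),
$$
\phi(\omega')\geq \frac{cv}{\log\log v}.
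$$
Since $v$ can be arbitrarily large, the last assertion of Lemma \ref{l:deformation} shows that the areas of the spheres $\omega'$ are unbounded.
\end{proof}

\section{Regularity for targets with expanding vector fields}\label{s:regularity}

In this section we prove Theorem \ref{t:regularity} and Corollary \ref{c:examples}. An expanding field rules out solitons whose lifts have bounded image. The point is that, by dimension reduction, these are the only ones that need to be considered.

\subsection{Proof of the gradient estimate}

\begin{lemma}[Liouville lemma]\label{l:liouville}
Suppose that $\tN$ is expansive. Then:
\begin{enumerate}
\item Every harmonic map from a closed connected manifold to $\tN$ is constant.
\item Every smooth $\psi:\R^l\to\tN$ with bounded image and bounded gradient that satisfies $\tau(\psi)=\frac12\,x\cdot\D\psi$ is constant.
\end{enumerate}
\end{lemma}

\begin{proof}
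Let $\beta=1$ in the first case and $\beta=e^{-\abs x^2/4}$ in the second, and denote the map by $\psi$ in both. Choose $X$ with $\cL_Xg>0$ on the closure of the image. The equation gives
$$
\operatorname{div}\big(\beta\,\langle\D\psi,X(\psi)\rangle\big)=\tfrac12\,\beta\sum_i\cL_Xg(\partial_i\psi,\partial_i\psi).
$$
The left side has integral zero, and the right side is positive wherever $\D\psi\neq0$.
\end{proof}

In particular, $N$ has no harmonic $k$-spheres for $k\geq2$, since these would lift to $\tN$.

Write $P_r^-(x,t)=B_r(x)\times(t-r^2,t]$. We use the following facts about smooth solutions of (\ref{e:hmf}) with bounded initial energy, at times bounded away from $0$.
\begin{enumerate}
\item[(F1)] Struwe's monotonicity formula holds \cite{Struwe,CS}. It gives uniform bounds for $r^{2-m}\int_{B_r}\abs{\D u(t)}^2$ and $r^{2-m}\int_{P^-_r}\abs{\partial_tu}^2$.
\item[(F2)] There are $\eps,c>0$ such that $r^{-m}\int_{P_r^-(x,t)}\abs{\D u}^2<\eps$ implies scale invariant bounds for all derivatives of $u$ on $P^-_{cr}(x,t)$ \cite{Struwe,CS}.
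\item[(F3)] If $N$ has no harmonic two-spheres, then every sequence of such solutions, or of their parabolic rescalings, has a subsequence along which $u$ and $\D u$ converge strongly in $L^2_{\rm loc}$. This is due to Lin-Wang \cite[Prop.~4.1]{LW}; see also \cite[Sec.~3]{CHN}.
\end{enumerate}

Limits as in (F3) are weak solutions that inherit (F1) and (F2). We consider them for $t\leq0$, and call a point $(x,t)$ \emph{singular} if the smallness condition in (F2) fails there for all small $r$. A limit of rescalings about a fixed point, with scales tending to zero, is called a \emph{tangent flow}. By a diagonal argument, it is again a limit of rescaled smooth solutions. By (F1) it is \emph{selfsimilar}, i.e.
\begin{equation}\label{e:selfsimilar}
x\cdot\D w+2t\,\partial_tw=0\qquad\text{on }\R^m\times(-\infty,0).
\end{equation}
By (F3), a tangent flow at a singular point is nonconstant.

\begin{proof}[Proof of Theorem \ref{t:regularity}]
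It suffices to prove (\ref{e:gradient}) on the interval of smooth existence. Suppose that there are solutions $u_k$ with bounded initial energy and points $(x_k,t_k)$, with $t_k\geq t_0$, at which $\abs{\D u_k}\to\infty$. Translate $t_k$ to $0$ and pass to a limit as in (F3), with $x_k\to x_\infty$. By (F2), the point $(x_\infty,0)$ is singular. Hence the class $\cW$ of nonconstant selfsimilar limits of rescalings of the $u_k$ is nonempty. We will show that it is empty.

For $w\in\cW$, let $V(w)\subset\R^m$ be the space of directions along which $w$ is translation invariant. Let $w'$ be a tangent flow of $w$ at a singular point $(x_0,s_0)$. Then $w'\in\cW$ and $V(w')\supset V(w)$. Rescaling (\ref{e:selfsimilar}) about $(x_0,s_0)$ and using the bounds in (F1) shows:
\begin{itemize}
\item if $s_0<0$, then $w'$ is independent of time;
\item if $s_0=0$, then $x_0\in V(w')$.
\end{itemize}

\emph{Step 1: no element of $\cW$ is independent of time.} Otherwise, choose such an element $w$ with $\dim V(w)$ maximal. Its tangent flows are also independent of time, so by maximality there are no singular points $(x_0,0)$ with $x_0\notin V(w)$. Thus $w$ is a harmonic map on $V(w)^\perp\cong\R^l$ that is homogeneous of degree zero and smooth away from the origin. If $l\leq2$, then $w$ is constant because its energy is locally finite. If $l\geq3$, then its restriction to $S^{l-1}$ is constant by Lemma \ref{l:liouville}. In both cases we have a contradiction.

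\emph{Step 2: conclusion.} By Step 1, the elements of $\cW$ have no singular points with $s_0<0$. Choose $w\in\cW$ with $\dim V(w)$ maximal, and regard it as a flow on $V(w)^\perp\cong\R^l$. Since $w$ is nonconstant, $l\geq1$. We have $w(x,t)=\psi(x/\sqrt{-t})$, where $\psi$ is smooth and $\tau(\psi)=\frac12\,x\cdot\D\psi$. By maximality, no point $(x_0,0)$ with $x_0\neq0$ is singular. So $\abs{\D w}+\abs{\partial_tw}\leq C$ on $\{\abs x=1\}\times[-1,0)$. Since $\psi(R\theta)=w(\theta,-R^{-2})$ for $\abs\theta=1$, it follows that
$$
\abs{\D\psi(x)}\leq C\abs x^{-1},\qquad \abs{\partial_R\psi(R\theta)}\leq CR^{-3}\qquad(\abs x,R\geq1).
$$
Thus the images under $\psi$ of the rays from the origin have uniformly bounded length, and the lift of $\psi$ to $\tN$ has bounded image. By Lemma \ref{l:liouville}, $\psi$ is constant, which is a contradiction.
\end{proof}

\subsection{Examples}

\begin{lemma}\label{l:derivation}
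Let $G$ be a simply connected Lie group with a left invariant metric. Suppose that its Lie algebra $\fg$ has a derivation $D$ such that $\langle Dw,w\rangle\geq0$ for all $w$, with equality only if $w\perp[\fg,\fg]$. Then $G$ is expansive.
\end{lemma}

\begin{proof}
The derivation integrates to a one-parameter group of automorphisms of $G$. Its generator $X$ satisfies $\cL_Xg(w,w)=2\langle Dw,w\rangle$, where tangent vectors are identified with $\fg$ by left translation.

The homomorphism $\pi:G\to\fg/[\fg,\fg]$ is a Riemannian submersion onto a Euclidean space, with horizontal space $[\fg,\fg]^\perp$. Put $f=\frac12\abs\pi^2$. Horizontal geodesics project to straight lines, so $\Hess f(w,w)=\abs w^2$ for horizontal $w$. Thus $\cL_Xg\geq0$, and $\cL_{\D f}g=2\Hess f$ is positive on the nonzero null vectors of $\cL_Xg$. On any given compact set, the field $CX+\D f$ is therefore expanding for large $C$.
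\end{proof}

\begin{proof}[Proof of Corollary \ref{c:examples}]
We apply Lemma \ref{l:derivation}. In case (i), let $D=1$ on $[\fg,\fg]^\perp$ and $D=2$ on $[\fg,\fg]$. In case (ii), there is a positive definite symmetric derivation, by \cite{Lauret}. In case (iii), let $D$ be the orthogonal projection onto the abelian ideal $\R^n$, which contains $[\fg,\fg]$.

Each of $\R^3$, $\mathbb H^3$, $\mathbb H^2\times\R$, $\mathrm{Nil}$ and $\mathrm{Sol}$ is a group $\R^2\rtimes\R$ with a left invariant metric. The same is true, up to isometry, of $\widetilde{\mathrm{SL}}_2(\R)$. Indeed, its metric
$$
y^{-2}(dx^2+dy^2)+(dz+y^{-1}dx)^2
$$
is invariant under the translations in $(x,z)$ and under the dilations in $(x,y)$, and these generate a simply transitive group $\R^2\rtimes\R$.
\end{proof}

\section{Nilmanifolds with harmonic spheres}\label{s:nil}

In this section we prove Theorem \ref{t:nil}. The groups that we use are graded, so by Lemma \ref{l:derivation} the metric must not make the grading orthogonal. We choose a metric that strongly couples the second layer to the third. This creates a deep well for the energy of equivariant spheres.

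\subsection{The group and its equivariant spheres}

Fix $k\geq1$ and put $n=k+1$. Let $E_1=E_3=E_4=E_5=\R^n$ and $E_2=\R$. Let $\fg$ be the algebra of strictly upper triangular block matrices on $E_1\oplus\dots\oplus E_5$, modulo the ideal formed by the blocks $15$ and $25$. Thus $\xi\in\fg$ has the eight blocks
$$
\xi_{12},\ \xi_{23},\ \xi_{34},\ \xi_{45};\qquad \xi_{13},\ \xi_{24},\ \xi_{35};\qquad \xi_{14}.
$$
The group $G=1+\fg$ is simply connected and three-step nilpotent. The elements with integer entries form a lattice $\Gamma$. Multiplying each block $\xi_{ij}$ by $s^{j-i}$ defines an automorphism $\delta_s$. As $s\to0$, it shrinks a compact fundamental domain of $\Gamma$ to the identity. Hence $\diam(\delta_s\Gamma\backslash G)\to0$ for any left invariant metric, which provides the lattices in Theorem \ref{t:nil}.

The group $O(n)$ acts on $G$ by automorphisms, through conjugation with $\operatorname{diag}(R,1,R,R,R)$. It preserves the Frobenius norm $\abs\xi$ and the subspace
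\begin{equation}\label{e:D}
\cD=\big\{\xi:\ \xi_{23}=\xi_{12}^T,\ \ \xi_{45}=\xi_{34},\ \ \xi_{24}=0,\ \ \xi_{13}=\xi_{35}=2\xi_{14},\ \ \xi_{13}^T=-\xi_{13}\big\}.
\end{equation}
For $\Lambda\geq1$, let $g_\Lambda$ be the left invariant metric given by $\abs\xi^2+\Lambda\abs{\xi^\perp}^2$, where $\xi^\perp$ is the component orthogonal to $\cD$. Then $O(n)$ acts by isometries. Let $G^{O(n)}$ denote its group of fixed points.

\begin{lemma}\label{l:equivariant}
There is a family of $O(n)$-equivariant maps $u_z:S^k\to G$, depending polynomially on $z\in\R^8$, with the following properties.
\begin{enumerate}
\item Every equivariant map $S^k\to G$ is uniquely of the form $b\,u_z$ with $b\in G^{O(n)}$, and $b$ and $z$ depend smoothly on the map. For $z=0$ we have $u_z\equiv1$.
\item The form $u_z^{-1}du_z$ takes values in $\cD$ for exactly three values of $z$, namely $0$ and two others $z_\pm$.
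\item The map $u_z$ is an embedding for $z$ near $z_+$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\omega\in S^k$, put $e_i=\omega$ for $i\neq2$, and $e_2=1$. Let $h=(h_{ij})$ be a strictly upper triangular real $5\times5$ matrix, again modulo the entries $15$ and $25$. Define an equivariant map $u=u^h$ by
$$
(u-1)_{ij}=h_{ij}\,e_ie_j^T .
$$

The value of an arbitrary equivariant map at $\omega$ is fixed by the stabilizer $O(k)$. So its vector blocks are multiples of $\omega$ or $\omega^T$, and its square blocks are combinations of the identity and $\omega\omega^T$. The coefficients of the identity describe the action on $\omega^\perp$, so they behave multiplicatively. They determine a unique $b\in G^{O(n)}$, and left multiplication by $b^{-1}$ removes them. Thus the map is uniquely of the form $b\,u^h$.

Put $h^*=1-(1+h)^{-1}=h-h^2+h^3$. We have $e_i^Te_i=1$, $e_i^Tde_i=0$ and $(1-h^*)h=h^*$. Therefore $\xi=u^{-1}du$ has the blocks
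$$
\xi_{ij}=h_{ij}\,de_i\,e_j^T+h^*_{ij}\,e_i\,de_j^T .
$$
We use the coordinates $z=(a_1,a_2,c_1,c_2,q,s_{13},s_{35},s_{14})$, where
$$
(a_1,a_2,c_1,c_2)=(h_{12},h_{23},h_{34},h_{45}),\qquad q=h^*_{24},\qquad s_{ij}=\tfrac12(h_{ij}+h^*_{ij}).
$$
This is a triangular polynomial change of variables, and we write $u_z=u^h$. With
$$
\sigma=d\omega\,\omega^T+\omega\,d\omega^T,\qquad \alpha=d\omega\,\omega^T-\omega\,d\omega^T,
$$
we obtain
\begin{gather*}
\xi_{12}=a_1\,d\omega,\qquad \xi_{23}=a_2\,d\omega^T,\qquad \xi_{24}=q\,d\omega^T,\qquad \xi_{34}=c_1\sigma,\qquad \xi_{45}=c_2\sigma,\\
\xi_{ij}=s_{ij}\,\sigma+t_{ij}\,\alpha\qquad\text{for }ij=13,\,35,\,14,
\end{gather*}
where $t_{ij}=\frac12(h^2-h^3)_{ij}$. Since $h_{24}=q+a_2c_1$ and $h_{13}=s_{13}+\frac12a_1a_2$, we find
$$
t_{13}=\tfrac12a_1a_2,\qquad t_{35}=\tfrac12c_1c_2,\qquad t_{14}=\tfrac12(a_1q+c_1s_{13})+\tfrac14a_1a_2c_1 .
$$

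By (\ref{e:D}), $\xi$ takes values in $\cD$ if and only if $a_2=a_1$, $c_2=c_1$, $q=s_{13}=s_{35}=s_{14}=0$, and
$$
a_1^2=c_1^2=a_1^2c_1 .
$$
The solutions are $(a_1,c_1)=(0,0)$ and $(\pm1,1)$. Near $z_+$ we have $a_1\neq0$, so the block $(u_z)_{12}=a_1\omega$ is already an embedding.
\end{proof}

With respect to $g_\Lambda$, we therefore have
\begin{equation}\label{e:reduced}
E(b\,u_z)=F(z)+\Lambda\Phi(z),
\end{equation}
where $F$ and $\Phi$ are nonnegative polynomials that do not depend on $\Lambda$, and $\Phi$ vanishes only at $0$ and $z_\pm$. Fix $\eta>0$ so small that the ball $B=\{\abs{z-z_+}\leq3\eta\}$ contains neither $0$ nor $z_-$, and $a_1\neq0$ on $B$. Then
\begin{equation}\label{e:shell}
\Phi\geq c>0\qquad\text{on the shell }\ \eta\leq\abs{z-z_+}\leq3\eta .
\end{equation}
In the rest of this section, the constants $c$, $C$ and $C_0$ are independent of $\Lambda$.

\begin{proof}[Proof of Theorem \ref{t:nil}(a)]
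The value of (\ref{e:reduced}) at $z_+$ is $F(z_+)$, while on $\partial B$ it is at least $c\Lambda$. So for large $\Lambda$ its minimum over $B$ is attained at an interior point $z$. By Lemma \ref{l:equivariant}, $u_z$ is then a critical point of $E$ among equivariant maps. Its tension field is an equivariant variation field, and must therefore vanish. The induced metric is $O(n)$-invariant, so $u_z$ is a homothetic harmonic embedding. Its image is a minimal round sphere.
\end{proof}

\subsection{Blowup of the flow}

Let $k\geq2$ and $m=k+1$. We use polar coordinates $(r,\omega)\in[0,\pi]\times S^k$ on the round sphere $S^m$. For a smooth $O(n)$-equivariant map $u:S^m\to G$, Lemma \ref{l:equivariant} assigns a parameter $z(r)$ to each restriction $u(r,\cdot)$. The function $z$ is continuous on $[0,\pi]$, and $z(0)=0$.

\begin{lemma}[Cost of crossing the shell]\label{l:crossing}
If $\abs{z(r_0)-z_+}=2\eta$ for some $r_0\in(0,\pi/2]$, then
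$$
r_0^{2-m}\int_{\{r<r_0\}}\abs{\D u}^2\geq c\sqrt\Lambda .
$$
\end{lemma}

\begin{proof}
The parameter $z$ is a smooth function of $u(r,\omega)$ and is invariant under left translation by $G^{O(n)}$. Since $B$ is compact and $g_\Lambda\geq g_1$, we have $\abs{z'}\leq C\abs{\partial_ru}$ whenever $z\in B$. Let $I\subset[r_0/2,r_0]$ be the maximal interval ending at $r_0$ on which $z$ stays in the shell. By (\ref{e:reduced}) and (\ref{e:shell}),
$$
\int_{\{r<r_0\}}\abs{\D u}^2\geq c\,r_0^{m-1}\int_I\big(\abs{z'}^2+\Lambda r_0^{-2}\big)\,dr .
$$
If $I=[r_0/2,r_0]$, then the last integral is at least $\Lambda/(2r_0)$. Otherwise $\int_I\abs{z'}\geq\eta$, and it is at least $2\eta\sqrt\Lambda/r_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:nil}(b)]
Let $\chi:[0,\pi]\to[0,1]$ be smooth, equal to $1$ on $[\rho,\pi-\rho]$ and to $0$ near the endpoints, with $\abs{\chi'}\leq C/\rho$ and $\chi=0$ outside $[\rho/2,\pi-\rho/2]$. Define
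$$
u_0(r,\omega)=u_{\chi(r)z_+}(\omega).
$$
For $r\in[\rho,\pi-\rho]$, the form $u_0^{-1}du_0$ takes values in $\cD$, so the energy density does not depend on $\Lambda$ there. Since $m\geq3$, we get $E(u_0)\leq C+C\Lambda\rho^{m-2}$. Choosing $\rho$ small in terms of $\Lambda$, we can arrange that $E(u_0)\leq C_0$.

Project $u_0$ to a compact quotient of $G$, and suppose that its flow is smooth on $[0,1]$. The lift $u$ of the flow to $G$ is equivariant, by uniqueness. Let $z(r,t)$ be its parameter.

We have $E(u(t))\leq C_0$ for all $t$. If $\Lambda$ is large, then Lemma \ref{l:crossing} with $r_0=\pi/2$ shows that $\abs{z(\pi/2,t)-z_+}$ never equals $2\eta$. It vanishes at $t=0$, and so it is less than $2\eta$ at $t=1$. On the other hand, $z(0,1)=0\notin B$. Hence there is $r_0\in(0,\pi/2)$ with $\abs{z(r_0,1)-z_+}=2\eta$.

Let $h(x,s)$ be the heat kernel of $S^m$ centred at the pole $r=0$. By Hamilton's version \cite{Hamilton} of Struwe's formula, the quantity
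$$
(T-t)\int_{S^m}\abs{\D u(t)}^2\,h(\cdot,T-t)
$$
is nonincreasing in $t<T$, for any target. Take $T=1+r_0^2$. We have $h(\cdot,r_0^2)\geq cr_0^{-m}$ on $\{r<r_0\}$, and $h(\cdot,T)\leq C$. Comparing the times $t=1$ and $t=0$, and using Lemma \ref{l:crossing}, we obtain
$$
c\sqrt\Lambda\leq r_0^{2-m}\int_{\{r<r_0\}}\abs{\D u(1)}^2\leq C\,C_0 .
$$
This is false for large $\Lambda$. So the flow blows up by time $1$.
\end{proof}

\end{document}
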